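\documentclass[reqno,11pt]{amsart}
\usepackage[text={6in,8in},centering,letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sm}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title{Finding positive hyperbolic Reeb orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nondegenerate Reeb flow on a closed connected 3-manifold has a positive hyperbolic simple orbit unless it has exactly two simple orbits. This answers a question of Cristofaro-Gardiner, Hutchings, and Pomerleano. The proof sorts holomorphic curves by their topological complexity $J_+$, finds planar ones, and forces them to degenerate along a prescribed orbit.
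\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

This article determines when a three-dimensional Reeb flow can avoid positive hyperbolic orbits. Let $Y$ be a closed connected 3-manifold and $\lambda$ a nondegenerate contact form on $Y$. A simple Reeb orbit is \emph{elliptic}, \emph{positive hyperbolic}, or \emph{negative hyperbolic} according to whether its linearized return map has eigenvalues on the unit circle, the positive real axis, or the negative real axis. When the second type is absent, the differential of embedded contact homology (ECH) vanishes, and the $U$-map arranges the generators into sequences joined by holomorphic curves. Studying the topology of these curves leads to the following dichotomy.

\begin{theorem}
\label{thm:main}
A nondegenerate contact form on a closed connected 3-manifold either has exactly two simple Reeb orbits or has a positive hyperbolic simple Reeb orbit.
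\end{theorem}

Outside of $S^3$ and lens spaces there are always at least three simple orbits \cite[Theorem 1.3]{HT}. Hence we obtain an affirmative answer to \cite[Question 1.8]{CHP}:

\begin{cor}
\label{cor:main}
If $Y$ is neither $S^3$ nor a lens space, then every nondegenerate contact form on $Y$ has a positive hyperbolic simple Reeb orbit.
\end{cor}

Cristofaro-Gardiner, Hutchings, and Pomerleano proved this when $b_1(Y)>0$ \cite[Proposition 1.9]{CHP}. When $Y$ is not a graph manifold, it follows from the positivity of entropy established by Colin, Dehornoy, and Rechtman \cite{CDR}, together with Katok's horseshoe theorem. Shibata proved Theorem \ref{thm:main} for flows having an elliptic orbit \cite{S1}, and treated some further flows on $S^3$ with a symmetry \cite{S2}. To our knowledge, the case in which every simple orbit is negative hyperbolic remained open in general, even on $S^3$. It is the main content of this article:

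\begin{theorem}
\label{thm:neg}
There is no nondegenerate contact form on a closed 3-manifold all of whose simple Reeb orbits are negative hyperbolic.
\end{theorem}

The difficulty is that an ECH generator uses each hyperbolic orbit at most once. Thus one cannot compare two orbits by taking high multiples of them, and a period-doubling cascade can imitate the multiples of an elliptic orbit in any count of generators.

Our approach was suggested by the work of Kutluhan, Mati\'c, Van Horn-Morris, and Wand \cite{KMVW}. They sort Floer curves by an additive index $J_+$, which is computed from the ends of a curve but records its genus and its number of inputs. Their generators also have multiplicity one, and they gain room by adding parallel copies of arcs. We use $J_+$ in ECH, where Hutchings introduced it \cite{H2}, and apply it to the $U$-map instead of the differential. It produces infinitely many planar curves. Cutting these along a cover of a given orbit yields as many disjoint substitutes for that orbit as we wish, and these serve as its parallel copies. Comparing them shows that linking numbers are exactly proportional to periods, which contradicts the Weyl law for ECH.

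Several ingredients are borrowed from elsewhere. Averaging $J_+$ along a $U$-sequence comes from \cite{CHP}, and the linear bound that permits this with infinitely many orbits is in the spirit of \cite{CHHL2}. Moving the point constraint of the $U$-map and passing to a limit is used in \cite{CDR}. Filtration by linking with an orbit is due to Hutchings \cite{H3}. For flows with two simple orbits, proportionality of linking numbers and periods was proved in \cite{CHHL1}.

\subsection*{Future considerations}
Our argument relies on the vanishing of the differential, so it stops after producing one orbit.

\begin{ques}
Does a nondegenerate contact form with more than two simple Reeb orbits on a closed connected 3-manifold have infinitely many positive hyperbolic ones?
\end{ques}

\subsection*{Organization} The remaining sections are arranged as follows.
\begin{itemize}\leftskip0.275in
\item[{\bf Section \ref{sec:def}}] We state the facts about ECH that we use, and define the linking filtrations and $J_+$.
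\item[{\bf Section \ref{sec:order}}] We show that, without positive hyperbolic orbits, every linking filtration is monotone in the action.
\item[{\bf Section \ref{sec:hyp}}] We find and cut planar curves, proving Theorem \ref{thm:neg}.
\item[{\bf Section \ref{sec:ell}}] We give a short independent proof of Shibata's case and deduce Theorem \ref{thm:main}.
\item[{\bf Section \ref{sec:example}}] We check the conventions and the sharpness of the theorem on an ellipsoid.
\end{itemize}

\section{Definitions}
\label{sec:def}

\subsection{Background}
We will quote two results of \cite{CHP} about a nondegenerate contact form on a closed connected $Y$. If $b_1(Y)>0$, there is a positive hyperbolic simple orbit \cite[Proposition 1.9]{CHP}. If $c_1(\ker\lambda)$ is torsion, there are two or infinitely many simple orbits \cite[Theorem 1.4]{CHP}. In view of the first, we assume from now on that $b_1(Y)=0$. Put $\xi=\ker\lambda$ and $p=|H_1(Y;\Z)|$. Linking numbers in $Y$ then lie in $\frac1p\Z$.

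An \emph{orbit set} is a finite formal product $\alpha=\prod\gamma^{m_\gamma}$ of simple orbits. It has a homology class $[\alpha]$ and an action $\A(\alpha)=\sum m_\gamma\int_\gamma\lambda$. It is a \emph{generator} if $m_\gamma\le1$ for each hyperbolic $\gamma$. By nondegeneracy, only finitely many orbit sets have action below a given bound.

Fix a trivialization $\tau$ of $\xi$ over each simple orbit $\gamma$, and let $\theta_\tau(\gamma)$ be the rotation number of the linearized flow. It is irrational if $\gamma$ is elliptic and lies in $\frac12+\Z$ if $\gamma$ is negative hyperbolic. The $q$-fold cover has Conley--Zehnder index $\CZ_\tau(\gamma^q)=\lfloor q\theta_\tau\rfloor+\lceil q\theta_\tau\rceil$. Let $s_\tau(\gamma)$ be the linking number of $\gamma$ with its $\tau$-push-off. Let $c_\tau(\gamma)$ be $\frac1p$ times the relative Chern number of $\xi$ on a 2-chain with boundary $p\gamma$. Set
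\begin{equation}
\label{eq:index}
I(\alpha)=\sum_\gamma\Big(m_\gamma c_\tau(\gamma)+m_\gamma^2s_\tau(\gamma)+\sum_{q=1}^{m_\gamma}\CZ_\tau(\gamma^q)\Big)+\sum_{\gamma\ne\delta}m_\gamma m_\delta\lk(\gamma,\delta),
\end{equation}
where the last sum is over ordered pairs. Since $H_2(Y)=0$, the ECH index of any holomorphic current from $\alpha$ to $\beta$ is $I(\alpha)-I(\beta)$; see \cite[\S3]{H1} and \cite{CHHL1}.

Let $J$ be a generic $\lambda$-compatible almost complex structure on $\R\times Y$. For $\Gamma\in H_1(Y;\Z)$, the ECH chain complex over $\Z/2$ has as basis the generators in class $\Gamma$, and is graded by $I$. We use the following facts.

\begin{itemize}
\item[(E1)] Two homologous generators containing no positive hyperbolic orbit have even index difference \cite[\S3]{H1}.
\item[(E2)] Every $J$-holomorphic current has index at least $0$, with equality only for unions of trivial cylinders. A current of index $1$ consists of trivial cylinders and one embedded curve of index $1$. By the partition conditions, each end of this curve at a negative hyperbolic orbit has multiplicity at most $2$ \cite[Proposition 3.7 and \S3.9]{H1}.
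\item[(E3)] Let $z\in Y$ lie on no closed orbit, and let $J$ be generic for $z$. The map $U$ counts currents of index $2$ through $(0,z)$. Each consists of trivial cylinders and one connected embedded curve through $(0,z)$, whose ECH and Fredholm indices both equal $2$. We call this curve a \emph{$U$-curve} \cite[\S2]{HT}.
\item[(E4)] For each $\Gamma$, ECH is finite dimensional in each degree and vanishes in sufficiently negative degrees. In sufficiently large degrees it is alternately $\Z/2$ and $0$, and $U$ is an isomorphism for every choice of $(z,J)$. This follows from Taubes's isomorphism \cite{T} and the structure of monopole Floer homology of rational homology spheres \cite{KM}.
\item[(E5)] Let $\sigma_k$ be nonzero homogeneous classes for a fixed $\Gamma$, with degrees tending to infinity. Let $c(\sigma_k)$ be the least $L$ such that $\sigma_k$ is represented by a sum of generators of action at most $L$. Then $c(\sigma_k)^2/\deg\sigma_k\to\int_Y\lambda\wedge d\lambda$ \cite[Theorem 1.3]{CHR}.
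\end{itemize}

\subsection{The linking filtrations}
For a simple orbit $\gamma$, put $\theta_\gamma=\theta_\tau(\gamma)+s_\tau(\gamma)$, which does not depend on $\tau$. Define an additive function on orbit sets by
\[
F_\gamma(\alpha)=m_\gamma\theta_\gamma+\sum_{\delta\ne\gamma}m_\delta\lk(\gamma,\delta).
\]
If $\gamma$ is hyperbolic, then $F_\gamma$ takes values in $\frac1{2p}\Z$. The next lemma is a version of \cite[Lemma 5.1]{H3}.

\begin{lem}
\label{lem:positivity}
Let $C$ be a connected nonconstant holomorphic curve from $\alpha$ to $\beta$. Then $F_\gamma(\alpha)\ge F_\gamma(\beta)$. If $C$ does not cover $\R\times\gamma$, the inequality is strict in each of the following cases:
\begin{itemize}
\item $C$ intersects $\R\times\gamma$;
\item $\gamma$ is negative hyperbolic and $C$ has an end of multiplicity one at $\gamma$.
\end{itemize}
\end{lem}

\begin{proof}
Assume that $C$ does not cover $\R\times\gamma$, since otherwise $\alpha=\beta$. An end of $C$ of multiplicity $q$ at $\gamma$ has a winding number $w$ around $\gamma$ relative to $\tau$, and it links $\gamma$ exactly $w+qs_\tau(\gamma)$ times. By \cite{HWZ}, we have $w\le\lfloor q\theta_\tau(\gamma)\rfloor$ at a positive end and $w\ge\lceil q\theta_\tau(\gamma)\rceil$ at a negative end. The intersection number of $C$ with $\R\times\gamma$ is the linking number of $\gamma$ with a high slice of $C$ minus its linking number with a low slice. Therefore
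\[
F_\gamma(\alpha)-F_\gamma(\beta)=\#\big(C\cap(\R\times\gamma)\big)+\sum_{\text{ends at }\gamma}|q\theta_\tau(\gamma)-w|.
\]
The claims follow from positivity of intersections, and from $\theta_\tau(\gamma)\notin\Z$ in the last case.
\end{proof}

\subsection{The index $J_+$}
In this subsection all simple orbits are negative hyperbolic, so that generators are finite sets of simple orbits. Put $\rho(\alpha)=\sum_{\gamma\in\alpha}(2c_\tau(\gamma)+\CZ_\tau(\gamma))$. For homologous generators, Hutchings's index is
\begin{equation}
\label{eq:jplus}
J_+(\alpha,\beta)=I(\alpha)-I(\beta)-\rho(\alpha)+\rho(\beta)+|\alpha|-|\beta|.
\end{equation}
Consider a $U$-curve in a current from $\alpha$ to $\beta$, with genus $g$, positive ends $P\subset\alpha$, and negative ends $N\subset\beta$. Then $\alpha\sm P=\beta\sm N$, and the Fredholm index formula reads
\[
2=2g-2+|P|+|N|+\rho(P)-\rho(N).
\]
Substituting into \eqref{eq:jplus} gives
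\begin{equation}
\label{eq:genus}
J_+(\alpha,\beta)=2g-2+2|P|,
\end{equation}
the counterpart of the formula for $J_+$ in \cite[\S2.2]{KMVW}.

\begin{lem}
\label{lem:linear}
For each $\gamma$, the quantities $|\alpha|$, $|\rho(\alpha)|$, and $|F_\gamma(\alpha)|$ are bounded by a constant times $\A(\alpha)$.
\end{lem}

\begin{proof}
By additivity, it suffices to take $\alpha$ to be a simple orbit $\delta\neq\gamma$. The first bound holds because actions are bounded below by a positive number.

For the second, trivialize $\xi^{\otimes p}$ over $Y$. Transport an eigenvector of the return map once around $\delta$. Its $p$-th tensor power makes $p\rho(\delta)/2$ turns in this trivialization, and its angular speed is bounded by compactness of $Y$.

For the third, represent $\lk(\gamma,\cdot)$ by a closed 1-form on $Y\sm\gamma$ which is a constant linear combination of $dt$ and $d\varphi$ in tubular coordinates $(t,r,\varphi)$ near $\gamma$. The normal component of the Reeb field is $O(r)$, so this form is bounded on the Reeb field. Now integrate over $\delta$.
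\end{proof}

\section{Ordering the generators}
\label{sec:order}

In this section and the next two, we work toward a contradiction from the following assumption.
\begin{equation}
\label{eq:star}
\text{There are infinitely many simple orbits, and none is positive hyperbolic.}\tag{$*$}
\end{equation}

By (E1), the differential vanishes, so the generators form a basis of ECH. By (E4), all but finitely many generators in a class $\Gamma$ can be listed as $\alpha_1,\alpha_2,\dots$ with
\[
I(\alpha_{k+1})=I(\alpha_k)+2,\qquad U\alpha_{k+1}=\alpha_k.
\]
We call this list the \emph{tower} of $\Gamma$. For every $(z,J)$ as in (E3), there is a current from $\alpha_{k+1}$ to $\alpha_k$ containing a $U$-curve. Thus $\A(\alpha_k)$ is strictly increasing in $k$, and each $F_\gamma(\alpha_k)$ is nondecreasing by Lemma \ref{lem:positivity}.

By (E5), $\A(\alpha_k)^2/k$ has a positive finite limit. Hence the total number $\mathcal N(L)$ of generators of action at most $L$ satisfies
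\begin{equation}
\label{eq:weyl}
K^{-1}L^2\le \mathcal N(L)\le KL^2\qquad(L\ge1)
\end{equation}
for some constant $K$.

\begin{lem}
\label{lem:order}
If $\alpha$ and $\beta$ are homologous generators with $\A(\alpha)\ge\A(\beta)$, then $F_\gamma(\alpha)\ge F_\gamma(\beta)$ for every simple orbit $\gamma$.
\end{lem}

\begin{proof}
Choose a simple orbit $\delta$ occurring in neither $\alpha$ nor $\beta$, of action so large that $\alpha\delta$ and $\beta\delta$ both belong to the tower of their class. Then $\alpha\delta$ comes no earlier than $\beta\delta$. Hence $F_\gamma(\alpha\delta)\ge F_\gamma(\beta\delta)$, and we subtract $F_\gamma(\delta)$.
\end{proof}

\begin{lem}
\label{lem:count}
There is at most one elliptic simple orbit. Moreover, the number of simple orbits with action in $[T,T+1]$ is bounded independently of $T$.
\end{lem}

\begin{proof}
Two elliptic orbits alone produce at least $cL^2$ generators of action at most $L$, for some $c>0$. Adjoining subsets of $m$ further orbits gives $\liminf \mathcal N(L)/L^2\ge2^mc$. This contradicts \eqref{eq:weyl} for large $m$.

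Next, let $T\ge2$, and suppose that $s$ simple orbits have action in $[T,T+1]$. Any subset of them can be adjoined to any generator of action at most $T/2$. Thus $\mathcal N((2s+1)T)\ge2^s\mathcal N(T/2)$. By \eqref{eq:weyl}, $2^s\le4K^2(2s+1)^2$, which bounds $s$. Only finitely many orbits are involved when $T<2$.
\end{proof}

\section{Flows without elliptic orbits}
\label{sec:hyp}

Assume \eqref{eq:star}, and suppose that all simple orbits are negative hyperbolic. Let $\alpha_1,\alpha_2,\dots$ be the tower of the class $0$. By \emph{step $k$} we mean the passage from $\alpha_{k+1}$ to $\alpha_k$. Its \emph{energy} is $\A(\alpha_{k+1})-\A(\alpha_k)>0$. Write
\[
P_k=\alpha_{k+1}\sm\alpha_k,\qquad N_k=\alpha_k\sm\alpha_{k+1},\qquad J_+(k)=J_+(\alpha_{k+1},\alpha_k).
\]

\subsection{Finding planar curves}
The positive ends of a $U$-curve for step $k$ include $P_k$. So \eqref{eq:genus} shows that $J_+(k)$ is an even integer which is at least $2|P_k|-2$.

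\begin{defn}
Step $k$ is \emph{planar} if $J_+(k)=2|P_k|-2$.
\end{defn}

For a planar step, \eqref{eq:genus} forces every $U$-curve, for every choice of $(z,J)$, to have genus zero, positive ends exactly $P_k$, and negative ends exactly $N_k$.

\begin{prop}
\label{prop:planar}
Let $S$ be a finite set of simple orbits and $\epsilon>0$. There is a planar step $k$ of energy less than $\epsilon$ such that $F_\sigma(\alpha_{k+1})=F_\sigma(\alpha_k)$ for all $\sigma\in S$.
\end{prop}

\begin{proof}
We say \emph{almost all} to mean all outside a set of density zero. Since $\A(\alpha_n)=O(\sqrt n)$, almost all steps have energy below any given positive number. The sequence $F_\sigma(\alpha_n)$ is nondecreasing, lies in $\frac1{2p}\Z$, and is $O(\sqrt n)$ by Lemma \ref{lem:linear}. Hence it is unchanged in almost all steps. It therefore suffices to show that the planar steps do not have density zero.

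Suppose that they do. Summing \eqref{eq:jplus} and applying Lemma \ref{lem:linear}, we get
\[
\sum_{k\le n}J_+(k)=2n+O(\sqrt n).
\]
We have $|P_k|\le\frac12J_+(k)$ for a nonplanar step, and $|P_k|=\frac12J_+(k)+1$ for a planar one. Therefore
\[
\sum_{k\le n}|P_k|\le n+o(n),\qquad \sum_{k\le n}|N_k|=\sum_{k\le n}|P_k|-|\alpha_{n+1}|+|\alpha_1|\le n+o(n).
\]
Both $P_k$ and $N_k$ are nonempty when the energy is less than the smallest action of an orbit. It follows that almost all steps are \emph{swaps}, meaning that $|P_k|=|N_k|=1$. In particular, for every $r$ there are runs of $r$ consecutive swaps, arbitrarily high in the tower, each of energy less than $1/r$.

Two consecutive swaps high in the tower must involve a common orbit. Indeed, suppose that steps $k$ and $k-1$ involve four distinct orbits. Applying the swap of step $k-1$ directly to $\alpha_{k+1}$ gives a null-homologous generator other than $\alpha_k$, whose action lies strictly between $\A(\alpha_{k-1})$ and $\A(\alpha_{k+1})$. For large $k$ there is no such generator.

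The two orbits in a swap differ in action by its energy. Consequently, all orbits involved in one of our runs have actions in an interval of length $1$. The $r+1$ generators in the run are distinct and agree away from these orbits, so there are at least $\log_2(r+1)$ such orbits. For large $r$, this contradicts Lemma \ref{lem:count}.
\end{proof}

\subsection{Cutting planar curves}
We now construct substitutes for multiples of a hyperbolic orbit.

\begin{prop}
\label{prop:cut}
Let $\gamma$ and $\delta$ be simple orbits, not necessarily distinct. Let $S$ be a finite set of simple orbits and $\epsilon>0$. There are disjoint generators $P$ and $N$, both disjoint from $S$, and $m\in\{1,2\}$, such that
\begin{equation}
\label{eq:copy}
\begin{gathered}
[P]-[N]=m[\delta],\qquad F_\gamma(P)-F_\gamma(N)=mF_\gamma(\delta),\\
|\A(P)-\A(N)-m\A(\delta)|<\epsilon.
\end{gathered}
\end{equation}
\end{prop}

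\begin{proof}
Enlarge $S$ to contain $\gamma$ and $\delta$, and choose $k$ by Proposition \ref{prop:planar}. By the last case of Lemma \ref{lem:positivity}, the set $P_k\cup N_k$ is disjoint from $S$.

Fix a generic $J$ and a point $z$ on $\delta$. Choose points $z_n\to z$ lying on no closed orbit, and structures $J_n\to J$ with $J_n$ generic for $z_n$. Let $C_n$ be a $J_n$-holomorphic $U$-curve for step $k$ through $(0,z_n)$. It is a connected curve of genus zero from $P_k$ to $N_k$. By SFT compactness \cite{BEHWZ}, a subsequence converges to a connected $J$-holomorphic building of arithmetic genus zero from $P_k$ to $N_k$. Some nonconstant component of the building meets $\R\times\{z\}$.

Since $F_\delta(P_k)=F_\delta(N_k)$, Lemma \ref{lem:positivity} shows that no component decreases $F_\delta$. The component meeting $\R\times\{z\}$ must therefore cover $\R\times\delta$. Thus $\delta$ occurs in an orbit set between two levels, although it occurs in neither $P_k$ nor $N_k$. Hence some level has $\delta$ among its negative asymptotics but not its positive ones, and some lower level has the opposite property. Neither level is a union of covers of trivial cylinders. The ECH indices of all levels add up to $2$, so by (E2) these two levels have index $1$. Applying (E2) to the upper one, we find a component with a negative end at $\delta$ of multiplicity $m\le2$.

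Form the graph whose vertices are the components of the building and whose edges are its nodes and its matched pairs of ends. Because the arithmetic genus is zero, this graph is a tree. Removing the edge given by the end just found cuts the building into two parts. One part has positive ends $P\subset P_k$, and negative ends $N\subset N_k$ together with $\delta^m$. The other has positive ends $P_k\sm P$ together with $\delta^m$, and negative ends $N_k\sm N$. In particular, $[P]-[N]=m[\delta]$.

Let $G$ be either $\A$ or $F_\gamma$. Apply Stokes's theorem or Lemma \ref{lem:positivity} to every component, and sum over each part. Matched ends cancel, leaving
\[
G(P)-G(N)-mG(\delta)\ge0,\qquad G(P_k\sm P)+mG(\delta)-G(N_k\sm N)\ge0.
\]
The two left sides add up to $G(P_k)-G(N_k)$. This is less than $\epsilon$ for $G=\A$, and is zero for $G=F_\gamma$, which proves \eqref{eq:copy}.
\end{proof}

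\begin{cor}
\label{cor:prop}
For each simple orbit $\gamma$, there is a constant $c_\gamma$ such that $F_\gamma=c_\gamma\A$.
\end{cor}

\begin{proof}
Let $M$ be a positive multiple of $2p$. We first observe that Proposition \ref{prop:cut} remains true with $m$ replaced by $M$. Apply it $2M$ times with error $\epsilon/M$, each time adding to $S$ all orbits used so far. At least $M$ of the resulting pairs have the same $m$, and we take the union of $M/m$ of these. Note that $M[\delta]=0$.

Now let $\delta$ and $\delta'$ be simple orbits, and let $M$ and $M'$ be positive multiples of $2p$ with $M\A(\delta)>M'\A(\delta')$. Choose such a pair $(P,N)$ for $(\delta,M)$ and a pair $(P',N')$ for $(\delta',M')$, with all four sets disjoint. If the errors are small, then $P\cup N'$ and $N\cup P'$ are homologous generators and the first has the larger action. Lemma \ref{lem:order} gives
\[
MF_\gamma(\delta)\ge M'F_\gamma(\delta').
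\]
Letting $M/M'$ decrease to $\A(\delta')/\A(\delta)$, we find $F_\gamma(\delta)/\A(\delta)\ge F_\gamma(\delta')/\A(\delta')$. By symmetry, equality holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
Suppose that there is such a form. We may assume that $Y$ is connected, and then $b_1(Y)=0$ by \cite[Proposition 1.9]{CHP}. By (E4) there are infinitely many generators, hence infinitely many simple orbits. So \eqref{eq:star} holds and the results above apply.

Choose $\gamma\in P_1$. Lemma \ref{lem:positivity} gives $F_\gamma(\alpha_2)>F_\gamma(\alpha_1)$, so $c_\gamma>0$. By Corollary \ref{cor:prop}, every action lies in the discrete group $\frac1{2pc_\gamma}\Z$. The strictly increasing sequence $\A(\alpha_k)$ therefore grows at least linearly in $k$. This contradicts $\A(\alpha_k)=O(\sqrt k)$.
\end{proof}

\section{Flows with an elliptic orbit}
\label{sec:ell}

The case considered here is due to Shibata \cite{S1}. We include a different proof, so that Theorem \ref{thm:main} does not depend on that work.

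Assume \eqref{eq:star}, and suppose that there is an elliptic simple orbit $e$. It is unique by Lemma \ref{lem:count}. Write $F=F_e$ and $\theta=\theta_e$. The number $\theta$ is irrational, and it is positive by Lemma \ref{lem:order} applied to $e^p$ and the empty set. Each class contains a sequence of generators $\alpha e^{pj}$, $j\ge0$. Hence $F$ tends to infinity along every tower, and only finitely many generators have $F$ below a given bound.

Call a generator \emph{free} if it does not contain $e$. Free generators are exactly the finite sets of hyperbolic simple orbits. On free generators in class $\Gamma$, the values of $F$ lie in a coset $t_\Gamma+\Z\subset\frac1p\Z$, determined by the linking form of $[e]$ and $\Gamma$. On all other generators, $F$ is irrational.

\begin{prop}
\label{prop:unique}
For each $\Gamma$ and each sufficiently large $t\in t_\Gamma+\Z$, there is exactly one free generator $\beta$ in class $\Gamma$ with $F(\beta)=t$.
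\end{prop}

\begin{proof}
Let $V_\Gamma$ be the set of values of $F$ on generators in class $\Gamma$. It is discrete, and its gaps far enough out have length at most $p\theta$. Let $X_\Gamma=V_{\Gamma-[e]}+\theta$ be the set of values on nonfree generators. Let $\nu_\Gamma(x)$ be the number of free generators in class $\Gamma$ with $F<x$. We claim that
\begin{equation}
\label{eq:nu}
\nu_\Gamma(x)=\lfloor x-t_\Gamma\rfloor+\text{constant}\qquad\text{for all large }x\in X_\Gamma.
\end{equation}

Write $x=F(e\alpha)$. If $e$ has multiplicity $m$ in $e\alpha$, then $r=x-m\theta_\tau(e)$ lies in $t_\Gamma+\Z$, and \eqref{eq:index} gives
\[
I(e\alpha)-I(\alpha)=2r+2\lfloor x-r\rfloor+c_\tau(e)-s_\tau(e)+1=2\lfloor x-t_\Gamma\rfloor+\text{constant}.
\]
For a generator $\beta$ high in its tower, the number of homologous generators of action at most $\A(\beta)$ is $\frac12I(\beta)$ plus a constant. This number for $e\alpha$ exceeds the number for $\alpha$ by the count of free generators in class $\Gamma$ of action at most $\A(e\alpha)$. By Lemma \ref{lem:order}, that count is $\nu_\Gamma(x)$. This proves \eqref{eq:nu}.

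It remains to show that $(t,t+1)$ meets $X_\Gamma$ for all large $t\in t_\Gamma+\Z$. We may then apply \eqref{eq:nu} to one point of $(t-1,t)$ and one point of $(t,t+1)$.

Suppose that $(t,t+1)$ misses $X_\Gamma$. For each $j\geq1$, the interval $(t-j\theta,t+1-j\theta)$ then misses $V_{\Gamma-j[e]}$. Let $G_j$ be the component of $\R\sm V_{\Gamma-j[e]}$ containing it. If $t$ is large, the following holds for all $j$ up to any prescribed bound.

The interval $G_j$ has length at most $p\theta$. It is contained in $G_{j+1}+\theta$, which is a component of $\R\sm X_{\Gamma-j[e]}$ of length at least $1$. By \eqref{eq:nu}, this component contains the value of a free generator in class $\Gamma-j[e]$. Hence $G_j$ is a proper subinterval of it, and has an endpoint in $\frac1p\Z$.

Thus the intervals $G_j+j\theta$ increase with $j$, and each has an endpoint in $\frac1p\Z+j\theta$. Among any three consecutive ones, two have such an endpoint on the same side. These endpoints are at distance at least
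\[
\eta=\min_{i=1,2}\operatorname{dist}\big(i\theta,\tfrac1p\Z\big)>0.
\]
So $G_{j+2}$ is longer than $G_j$ by at least $\eta$. After boundedly many steps, this contradicts the bound $p\theta$.
\end{proof}

\begin{prop}
\label{prop:ell}
Assumption \eqref{eq:star} is incompatible with the existence of an elliptic simple orbit.
\end{prop}

\begin{proof}
All but finitely many hyperbolic simple orbits have $F>0$. Fix one such orbit $h$. Then $c=\lk(h,e)/\theta$ is irrational, and the additive function $\varepsilon=F_h-cF$ vanishes on $e$.

Fix a generator $\beta$ in a class $\Gamma$. All but finitely many generators $\alpha$ in that class satisfy $\A(\beta e^{pj})\le\A(\alpha)\le\A(\beta e^{p(j+1)})$ for some $j\geq0$. By Lemma \ref{lem:order}, the same inequalities hold for $F$ and for $F_h$. It follows that $\varepsilon$ is bounded on the set of all generators. Since every finite set of hyperbolic simple orbits is a generator,
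\[
\sum_\delta|\varepsilon(\delta)|<\infty.
\]
Here and below, $\delta$ ranges over the hyperbolic simple orbits.

Put $\omega=2pc$. Then $\omega F(\delta)\equiv-2p\,\varepsilon(\delta)$ modulo $\Z$. Moreover, $\omega F(\delta)$ is zero or irrational, so it is never in $\frac12+\Z$. Consequently,
\[
\kappa=\prod_\delta|\cos(\pi\omega F(\delta))|>0.
\]
For $\operatorname{Re}\zeta>0$, consider
\[
Z(\zeta)=\sum_{\alpha\text{ free}}\exp(-\zeta F(\alpha))=\prod_\delta\big(1+\exp(-\zeta F(\delta))\big).
\]
By Proposition \ref{prop:unique}, the series converges absolutely and equals a finite sum of exponentials plus $p$ geometric series with ratio $\exp(-\zeta)$. As $s\to0^+$, it follows that $Z(s)\to\infty$, whereas $Z(s+2\pi i\omega)$ stays bounded because $\omega\notin\Z$. On the other hand, applying $|1+r\exp(i\phi)|\ge(1+r)|\cos(\phi/2)|$, valid for $r>0$, to each factor gives
\[
|Z(s+2\pi i\omega)|\ge\kappa Z(s).
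\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that no simple orbit is positive hyperbolic. Then $b_1(Y)=0$ by \cite[Proposition 1.9]{CHP}. By Theorem \ref{thm:neg} there is an elliptic simple orbit, so by Proposition \ref{prop:ell} there are only finitely many simple orbits. Since $c_1(\xi)$ is torsion, \cite[Theorem 1.4]{CHP} shows that there are exactly two.
\end{proof}

\section{An example}
\label{sec:example}

Let $Y$ be the boundary of the ellipsoid $\{\pi|z_1|^2/a+\pi|z_2|^2/b\le1\}$ in $\mathbb C^2$, with $a/b$ irrational. The standard contact form has two simple orbits $\gamma_1$ and $\gamma_2$, of actions $a$ and $b$, and both are elliptic. Thus the first alternative in Theorem \ref{thm:main} does occur. We have $\lk(\gamma_1,\gamma_2)=1$ and $\theta_{\gamma_1}=a/b$, so
\[
F_{\gamma_1}(\gamma_1^m\gamma_2^n)=\frac{ma}{b}+n=\frac1b\,\A(\gamma_1^m\gamma_2^n).
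\]
The proportionality in Corollary \ref{cor:prop} therefore holds here as well. It is compatible with the Weyl law because $\theta_{\gamma_1}$ is irrational. For a hyperbolic orbit the corresponding number is rational, and this is the source of the contradiction in Section \ref{sec:hyp}.

\end{document}
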